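# Sparse Reweighted Updates Solve Zero-Sum Extensive-Form Games in Nearly Linear Time

Claude

*Autonomous unpublished manuscript*

## Abstract

First-order methods are the usual choice for large two-player zero-sum games with imperfect information. Methods with a $1/\varepsilon$ rate need a number of passes over the game that can grow linearly with its number of information sets. Methods that sample the game avoid this factor but need order $1/\varepsilon^2$ samples. We remove both losses. For every zero-sum game with perfect recall, with $d$ sequences and a sequence form of size $N$, our algorithm returns an $\varepsilon$-equilibrium in expected time $\tilde O(N+\sqrt{Nd}/\varepsilon)$, whatever the depth and shape of the game tree. This extends to all such games a bound known for matrix games. The algorithm updates one coordinate at a time, using the inverse-probability reweighting of Sparse Proximal SAGA with adaptively chosen probabilities.

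## 1 Introduction

Extensive-form games model sequential decisions under hidden information, with poker as the standard example. For two players with opposite interests and perfect recall, the sequence form (von Stengel, 1996) expresses an equilibrium as a solution of

$$
\boxed{\ \max_{x\in\mathcal X}\ \min_{y\in\mathcal Y}\ x^\top Ay\ }\tag{GAME}
$$

where $\mathcal X$ and $\mathcal Y$ are the players' sets of realization plans. We assume that $A\ge0$ and that $x^\top Ay\le1$ on $\mathcal X\times\mathcal Y$. Every game with payoffs in $[0,1]$ has this form, and each leaf of the game tree contributes to one entry of $A$. Let $d$ be the total number of sequences and let $N=\mathrm{nnz}(A)+d$. A pair of plans is an *$\varepsilon$-equilibrium* if

$$
\mathrm{gap}(x,y):=\max_{x'\in\mathcal X}x'^\top Ay-\min_{y'\in\mathcal Y}x^\top Ay'\le\varepsilon .
$$

When each player moves once, (GAME) is a matrix game. Mirror-prox then solves it in time $\tilde O(N/\varepsilon)$, and variance reduction improves this to $\tilde O(N+\sqrt{Nd}/\varepsilon)$ (Carmon et al., 2019). To our knowledge, neither bound was known for general game trees. We prove the stronger one.

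Our starting point is an idea of Pedregosa, Leblond and Lacoste-Julien (2017), developed for strongly convex finite sums. Their method updates only the blocks touched by a sample. On each such block, it scales the proximal term and the stored average gradient by the inverse probability of touching the block. Their analysis then pays for stale information with a negative squared gradient mapping. Their probabilities are fixed by the data. We let the algorithm choose them, so that each part of the game is updated as often as its current interaction with the rest requires.

**Contributions.** In §2 we give a sparse variance-reduced method for self-dual linear systems. Its cost depends on a weighted $\ell_1$ norm of a solution, and its guarantee holds on every coordinate (Theorem 1). In §3 we write any game as such a system, with weights for which this norm is $O(\log^2d)$. This yields our main result (Theorem 2).

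### 1.1 Related work

**Full-gradient methods.** Counterfactual regret minimization (Zinkevich et al., 2007) has a $1/\varepsilon^2$ guarantee. Dilated regularizers give a $1/\varepsilon$ rate (Hoda et al., 2010; Kroer et al., 2020). The best general bound we know uses $\tilde O(\log V/\varepsilon)$ passes, where $V$ counts the pure plans (Fan et al., 2024). The factor $\log V$ can be of order $d$. The block-coordinate method of Chakrabarti et al. (2023) also has a $1/\varepsilon$ rate, with a bound comparable to those of full-gradient methods.

**Sampling methods.** Monte Carlo regret minimization (Lanctot et al., 2009) updates only sampled parts of the tree. Baselines reduce its variance (Schmid et al., 2019) without improving its proven rate. With balanced exploration, $\tilde O(\mathrm{poly}(D)\,d/\varepsilon^2)$ sampled plays suffice in a game of depth $D$ (Bai et al., 2022; Fiegel et al., 2023).

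| Method | Games | Cost, up to logarithms |
|---|---|---|
| Dilated entropy | all | $N\log V/\varepsilon$ |
| Balanced sampling | all | $\mathrm{poly}(D)\,d/\varepsilon^2$ plays |
| Area convexity (Sherman, 2017; Jambulapati and Tian, 2023) | box–simplex | $N/\varepsilon$ |
| Variance reduction (Carmon et al., 2019) | matrix | $N+\sqrt{Nd}/\varepsilon$ |
| **This work** | **all** | $N+\sqrt{Nd}/\varepsilon$ |

**On the difficulty of a nearly linear bound.** The first obstacle is geometric. A set of plans can contain a cube of dimension $\Omega(d)$, on which strongly convex regularizers have a large range. The second is statistical. Variance reduction controls a weighted sum of errors, but a best response can exploit a part of the tree whose weight is tiny. The third is depth, because violations of the constraints defining a plan accumulate along the tree.

**Other approaches.** Variance-reduced and coordinate methods exist for general bilinear problems and variational inequalities (Carmon et al., 2020; Alacaoglu et al., 2020; Alacaoglu and Malitsky, 2022; Diakonikolas, 2024). Their bounds involve products of Lipschitz constants and diameters, which can be polynomial in $d$ for (GAME). Interior-point methods (Cohen et al., 2019) take superlinear time and remain preferable for very small $\varepsilon$.

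### 1.2 Definitions and notations

Products, quotients, absolute values and inequalities of vectors are taken entrywise, and $|M|$ is the entrywise absolute value of a matrix. We write $t_+=\max(t,0)$. The notation $\tilde O$ hides logarithmic factors. Real arithmetic and uniform random numbers have unit cost. We use $\mathbb E$ for the full expectation and $\mathbf E$ for the expectation over one iteration given the past.

A player's nonempty sequences are partitioned into *information sets* $I$, whose elements are called *actions*. Each $I$ has a parent sequence $\mathrm{par}(I)$, and this relation forms a tree rooted at the empty sequence $\varnothing$. A *plan* is a vector $x\ge0$ with $x_\varnothing=1$ and $\sum_{s\in I}x_s=x_{\mathrm{par}(I)}$ for all $I$.

## 2 Sparse Reweighted Extragradient

**Self-dual systems.** Let $M\in\mathbb R^{n\times n}$ be skew-symmetric and let $G(p)=Mp+c$. We assume that some $p^*$ satisfies

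$$
p^*\ge0,\qquad G(p^*)\le0,\qquad\langle c,p^*\rangle=0.\tag{SD}
$$

Let $m_a$ be one plus the number of nonzeros in row $a$ of $M$, and let $m=\sum_am_a$. The probability vector

$$
\pi_a=\tfrac12\Big(\frac1n+\frac{m_a}m\Big)
$$

measures the share of the work due to coordinate $a$.

**Definition 1.** A vector $\nu>0$ is *admissible* if $|M|(\pi/\nu)\le\nu$ and $|c|\le\nu$.

**The algorithm.** The inputs are an admissible $\nu$, a number $K\ge\max\{1,\langle\nu,p^*\rangle\}$ and an accuracy $\eta\in(0,1]$. Set

$$
\beta=\tfrac18\sqrt{n/m},\quad\theta=6\beta^2,\quad\ell=\log_2(2nK),\quad\bar\Omega=2^{10}K\ell,\quad T=440\,\ell/\eta .
$$

Each coordinate has a scale $\sigma_a$, a normalized iterate $z_a$ and a memory term $\alpha_a$. These determine the loads $L$, the rates $r$, the stored gradient $g$ and the mass $\Omega$:

$$
L=\nu+|M|\sigma,\qquad r=L/\nu,\qquad R=\textstyle\sum_ar_a,\qquad g=G(\sigma\alpha),\qquad\Omega=\langle\nu,\sigma\rangle .
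$$

They also determine a look-ahead point, which is evaluated only where needed:

$$
\hat z=(z+\beta g/L)_+,\qquad\hat p=\sigma\hat z .
$$

> **Algorithm 1.** Initialize $\sigma=\pi/\nu$ and $z=\alpha=0$. While $\Omega\le\bar\Omega$ and the recorded durations sum to less than $T$, repeat:
>
> 1. Record the point $\hat p$ with duration $\tau=(1-\theta)\beta/R$.
> 2. Sample $a$ with probability $r_a/R$.
> 3. *Refresh.* With probability $\theta$, replace both $z_a$ and $\alpha_a$ by their mean.
> 4. *Step.* Otherwise, sample $b$ with probability $|M_{ab}|\sigma_b/L_a$ and set $\chi=\mathrm{sign}(M_{ab})(\hat z_b-\alpha_b)$. With the remaining probability $\nu_a/L_a$, set $\chi=0$. Then set
> $$Y=\beta(g_a/L_a+\chi),\qquad\delta=(z_a+Y)_+-z_a,\qquad z_a\leftarrow z_a+\delta+\delta^2/12 .$$
> 5. *Overflow.* If $z_a\ge1$, set $z_a=\alpha_a=0$ and double $\sigma_a$.
>
> Return the duration-weighted average $p$ of the recorded points.

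Let $q_a=(1-\theta)r_a/R$ be the probability of a step at $a$. The step is a proximal step for the constraint $z_a\ge0$, along the unbiased estimate $g_a+L_a\chi$ of $G(\hat p)_a$. Its size is

$$
\frac{\beta}{L_a}=\frac1{q_a}\cdot\frac{\tau}{\nu_a}.
$$

Thanks to the factor $1/q_a$, every coordinate follows the same dynamics in expectation, although their update frequencies can differ by a factor of order $n$.

The doubling rule keeps these frequencies affordable. An overflow lowers our Lyapunov function by enough to pay for the resulting increase of $\Omega$. Admissibility turns the bound on $\Omega$ into a bound on the average rate.

**Relationship with existing methods.** The reweighted sparse step, and the use of the squared gradient mapping $(\hat z_a-z_a)^2$ to absorb errors, follow Pedregosa et al. (2017). The look-ahead is the extragradient step of Korpelevich (1976). It uses a stored gradient, as in Alacaoglu and Malitsky (2022). Scaling by absolute row sums is due to Pock and Chambolle (2011). That increasing a step size can produce a useful negative term was exploited by Agarwal et al. (2017). The term $\delta^2/12$ is a second-order correction of the kind used by Cesa-Bianchi et al. (2007). Here it controls the sampling error on coordinates of small weight.

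**Theorem 1.** *With probability at least $7/10$, the output $p\ge0$ of Algorithm 1 satisfies*

$$
G(p)\le\eta\,\nu\qquad\text{and}\qquad\langle c,p\rangle\ge-\eta K .
$$

*The expected running time is $O(m\ell^2+K\ell^3\sqrt{mn}/\eta)$.*

**Remark.** Individual rates $r_a$ may be large. Only their $\pi$-weighted average enters the running time, which is why the updates must be sparse. The proof is in Appendix B.

## 3 Extensive-Form Games

We first replace each player's tree by a shallow system of constraints. We then write (GAME) in the form (SD) and construct admissible weights.

### 3.1 Analysis framework

We may assume that every information set has exactly two actions. A single action can be identified with its parent sequence by adding the corresponding rows or columns of $A$. A choice among $k\ge3$ actions can be made through $k-1$ successive binary choices, with zero payoffs on the new sequences. These changes preserve the game and increase $d$ and $N$ by at most a constant factor.

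**Definition 2.** A *flow system with $H$ levels* is a finite set of variables, partitioned into nonempty sets $I$ called *constraints*. Each constraint has a level in $\{1,\dots,H\}$ and a set $P(I)$ of parent variables, all belonging to constraints of lower level. Exactly one constraint, the root $o$, has level 1. Put

$$
x_I=\sum_{s\in I}x_s,\qquad(Ex)_I=x_I-\sum_{s\in P(I)}x_s,
$$

and let $e$ be the indicator vector of $o$. A *flow* is a vector $x\ge0$ with $Ex=e$.

Such systems are decision problems on directed acyclic graphs, as used by Zhang et al. (2023). We again call the elements of $I$ its actions.

### 3.2 Properties

The first property removes the depth of the game. It combines heavy paths (Sleator and Tarjan, 1983) with balancing in the spirit of Brent (1974).

**Lemma 1 (Shallow representation).** *For each player, one can build in time $O(d\log d)$ a flow system with $O(d)$ variables and $H=O(\log^2d)$ levels such that:*

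1. *The variables include the sequences, and restriction to the sequences is a bijection from flows to plans.*
2. *Every row of $E$ has at most three nonzeros, as does every column that is not a sequence.*
3. *On flows, each quantity $x_s$ or $x_I$ is the sum of the plan over a fixed nonempty set of sequences. Each sequence belongs to $O(\log d)$ of these sets.*

Let $(E,e)$ and $(F,f)$ describe the two players' flow systems, and pad $A$ with zeros on the new variables. Introduce one multiplier per constraint, collected in vectors $u$ and $v$. For $p=(x,y,u,v)$, define

$$
G(p)=\big(Ay-E^\top u,\ \ F^\top v-A^\top x,\ \ Ex-e,\ \ f-Fy\big).\tag{1}
$$

This has the form $Mp+c$, with $M$ skew-symmetric, $c=(0,0,-e,f)$, $n=O(d)$ and $m=O(N)$.

**Lemma 2 (Rounding).** *There is a set $\mathcal P$ of nonnegative vectors, containing a solution of (SD) for (1), with the following property. Any $p\ge0$ can be converted in time $O(N)$ into plans $\tilde x,\tilde y$ such that*

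$$
\mathrm{gap}(\tilde x,\tilde y)\le\sup_{p'\in\mathcal P}\langle G(p),p'\rangle-\langle c,p\rangle .
$$

The weights come from a balanced strategy, a device from sampling methods for games (Farina et al., 2020; Bai et al., 2022). We balance with respect to the work shares $\pi$.

**Lemma 3 (Weights).** *In time $O(N\log d)$ one can compute an admissible $\nu$ and a number $K=O(\log^2d)$, with $K\ge1$, such that $\langle\nu,p'\rangle\le K$ for all $p'\in\mathcal P$.*

### 3.3 Analysis

**Theorem 2.** *For every instance of (GAME) and every $\varepsilon\in(0,1]$, there is a randomized algorithm that always returns an $\varepsilon$-equilibrium and runs in expected time*

$$
O\Big(N\log^2d+\frac{\sqrt{Nd}}{\varepsilon}\log^7d\Big).
$$

The algorithm runs Algorithm 1 on (1), rounds the output, and repeats until the gap is at most $\varepsilon$. The proofs for this section are in Appendix C. Since $d\le N$, we obtain the following.

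**Corollary 1.** *An $\varepsilon$-equilibrium can be computed in expected time $\tilde O(N/\varepsilon)$. If $\varepsilon\ge\sqrt{d/N}$, expected time $\tilde O(N)$ suffices.*

Up to logarithms, Theorem 2 improves the full-gradient bound by a factor $\log V\cdot\min\{\sqrt{N/d},1/\varepsilon\}$. When $\varepsilon<\sqrt{d/N}$, it is also smaller than the sampling bound $d/\varepsilon^2$, and it has no polynomial dependence on depth. For larger $\varepsilon$, it is nearly the cost of reading the game.

## 4 Conclusion and future work

Zero-sum extensive-form games can be solved within the variance-reduced time bound for matrix games, up to logarithms. The method keeps its regularization weights fixed and adapts how often each coordinate is updated. Inverse-probability reweighting makes this possible without bias.

The result is theoretical: we have not optimized the logarithmic factors, analyzed finite precision or run experiments. We also do not claim that $\sqrt{Nd}/\varepsilon$ is optimal. A natural next step is a version for games that are available only through a simulator.

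## Appendix A. Basic properties

**Lemma 4 (Gradient mapping inequality).** *Let $z\in[0,1)$, $|Y|\le3/8$ and $Y^0\in\mathbb R$. Put $\hat z=(z+Y^0)_+$, $\delta=(z+Y)_+-z$ and $z^+=z+\delta+\delta^2/12$. Then $\delta\ge Y$, $|\delta|\le|Y|$, $0\le z^+\le3/2$, and*

$$
\tfrac12(z^+)^2-\tfrac12z^2\le Y\hat z-\tfrac14(\hat z-z)^2+\tfrac34(Y-Y^0)^2 .
$$

*Proof.* The first three claims are immediate. Let $w=(z+Y)_+$. Since $w(w-z-Y)=0$,

$$
\tfrac12w^2-\tfrac12z^2=Yw-\tfrac12(w-z)^2 .
$$

The optimality condition for the projection $\hat z$ gives $Y^0(w-\hat z)\le(\hat z-z)(w-\hat z)$. Write $Yw=Y\hat z+(Y-Y^0)(w-\hat z)+Y^0(w-\hat z)$ and expand $(w-z)^2$ around $\hat z$. This gives

$$
\begin{aligned}
\tfrac12w^2-\tfrac12z^2&\le Y\hat z+(Y-Y^0)(w-\hat z)-\tfrac12(w-\hat z)^2-\tfrac12(\hat z-z)^2\\
&\le Y\hat z-\tfrac12(\hat z-z)^2+\tfrac12(Y-Y^0)^2 .
\end{aligned}
$$

Finally, $w\le z^+\le3/2$ and $|w-\hat z|\le|Y-Y^0|$, so

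$$
\tfrac12(z^+)^2-\tfrac12w^2\le\tfrac18\delta^2\le\tfrac14(\hat z-z)^2+\tfrac14(Y-Y^0)^2 .
$$

Adding the last two displays proves the claim. ∎

**Lemma 5.** *If $\delta$ is a random variable with $|\delta|\le1$, then*

$$
\mathbb E\exp\big(-\tfrac1{12}(\delta+\tfrac1{12}\delta^2)\big)\le\exp\big(-\tfrac1{12}\mathbb E\delta\big).
$$

*Proof.* Apply $e^{t-t^2}\le1+t$, valid for $t\ge-1/2$, with $t=-\delta/12$. Take expectations and use $1+\mathbb Et\le e^{\mathbb Et}$. ∎

## Appendix B. Sparse Reweighted Extragradient

The proof of Theorem 1 has three parts:

- Lemma 6 gives the invariants, unbiasedness and a bound on the average rate.
- Lemma 7 shows that the sampling errors and the growth of the scales are paid for.
- Lemma 8 bounds the accumulated violation of each inequality.

**Lemma 6.** *At the start of each iteration, $z,\alpha\in[0,1)^n$, and any step satisfies $|Y|\le3/8$. Moreover,*

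$$
\mathbf E\big[Y\,\mathbb 1\{\text{step at }a\}\big]=\tau\,G(\hat p)_a/\nu_a,\tag{2}
$$

$$
\sum_ar_a\le4n\bar\Omega,\qquad\sum_am_ar_a\le4m\bar\Omega .\tag{3}
$$

*Each coordinate overflows at most $12\ell$ times.*

*Proof.* Averaging and the overflow rule preserve $z,\alpha\in[0,1)^n$. Hence $|g|\le|M|\sigma+|c|\le L$ and $0\le\hat z\le1+\beta$. Since $\beta\le1/8$, we get $|Y|\le\beta(2+\beta)\le3/8$.

Given a step at $a$, the mean of $\chi$ is

$$
\sum_b\frac{M_{ab}\sigma_b}{L_a}(\hat z_b-\alpha_b)=\frac{G(\hat p)_a-g_a}{L_a}.
$$

Together with $q_a\beta/L_a=\tau/\nu_a$, this proves (2).

Since $|M|$ is symmetric and $\nu$ is admissible,

$$
\sum_a\pi_ar_a=1+\big\langle|M|(\pi/\nu),\sigma\big\rangle\le1+\Omega\le2\bar\Omega .
$$

The bounds $\pi_a\ge1/(2n)$ and $\pi_a\ge m_a/(2m)$ give (3).

An iteration at most doubles $\Omega$, so $\Omega\le2\bar\Omega$ throughout. After $k$ overflows at $a$, we have $\nu_a\sigma_a=2^k\pi_a\ge2^k/(2n)$. Therefore

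$$
k\le\log_2(4n\bar\Omega)=\ell+11+\log_2\ell\le12\ell .\qquad∎
$$

By (3), each duration is at least $(1-\theta)\beta/(4n\bar\Omega)$. The number of iterations is thus deterministically

$$
O(Tn\bar\Omega/\beta)=O(K\ell^2\sqrt{mn}/\eta).\tag{4}
$$

This justifies the uses of optional stopping below.

**Lemma 7 (Lyapunov inequality).** *Let*

$$
\Psi=\tfrac12\sum_a\nu_a\sigma_a\,(1+z_a^2+\alpha_a^2),
$$

*and let $\Psi^+$ be its value after one iteration. Then $\mathbf E\Psi^+-\Psi\le\tau\langle c,\hat p\rangle$.*

*Proof.* An overflow does not increase $\Psi$. Indeed, the term of $a$ is at least $\nu_a\sigma_a$ beforehand, because $z_a\ge1$. It equals that same number afterwards. It remains to consider refreshes and steps.

Note that $r_a\nu_a=L_a$, and define

$$
\Gamma_1=\frac1R\sum_aL_a\sigma_a(\hat z_a-z_a)^2,\qquad\Gamma_2=\frac1R\sum_aL_a\sigma_a(z_a-\alpha_a)^2 .
$$

A refresh lowers $\frac12(z_a^2+\alpha_a^2)$ by $\frac14(z_a-\alpha_a)^2$. Refreshes therefore contribute $-\theta\Gamma_2/4$ in expectation.

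For a step, apply Lemma 4 with $Y^0=\beta g_a/L_a$, so that $Y-Y^0=\beta\chi$. We bound the contributions of its three terms in turn.

By (2) and skew-symmetry, the first term contributes $\tau\langle G(\hat p),\hat p\rangle=\tau\langle c,\hat p\rangle$. The second contributes $-(1-\theta)\Gamma_1/4$. The third contributes at most

$$
\frac{3\beta^2}{4R}\sum_{a,b}\sigma_a|M_{ab}|\sigma_b(\hat z_b-\alpha_b)^2
\le\frac{3\beta^2}{4R}\sum_bL_b\sigma_b(\hat z_b-\alpha_b)^2
\le\frac{3\beta^2}2(\Gamma_1+\Gamma_2).
$$

Since $\theta=6\beta^2\le1-\theta$, the negative terms absorb this quantity. ∎

Index the iterations by $t$, and define the sums over the whole run

$$
C_a=\sum_t\tau_t\,G(\hat p_t)_a/\nu_a,\qquad S=\sum_t\tau_t\langle c,\hat p_t\rangle .
$$

**Lemma 8 (Coordinatewise bound).** *For every $a$ and every $h\ge0$,*

$$
\Pr(C_a>32\ell+h)\le e^{-h/12}.
$$

*Proof.* Let $U_a$ be the sum of the increments $\delta+\delta^2/12$ applied to $z_a$. A refresh preserves $z_a+\alpha_a$, and an overflow lowers it by at most $5/2$. Its final value is less than 2. By Lemma 6,

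$$
U_a\le\tfrac52\cdot12\ell+2\le32\ell .
$$

In a given iteration, let $\delta^a$ equal $\delta$ if a step is taken at $a$, and 0 otherwise. Since $\delta\ge Y$, equation (2) gives $\mathbf E\delta^a\ge\tau G(\hat p)_a/\nu_a$. By Lemma 5, the process $\exp((C_a-U_a)/12)$, evaluated along the partial sums, is a supermartingale starting at 1. Markov's inequality completes the proof. ∎

**Proof of Theorem 1.** For any $\hat p\ge0$, skew-symmetry and (SD) give

$$
\langle G(\hat p),p^*\rangle=-\langle\hat p,Mp^*\rangle\ge\langle c,\hat p\rangle .
$$

Hence $S\le\sum_a\nu_ap^*_aC_a$. Integrating Lemma 8 gives $\mathbb E(C_a)_+\le32\ell+12\le44\ell$, and therefore

$$
\mathbb ES_+\le44K\ell .
$$

Initially $\Psi=1/2$, and at all times $\Psi\ge\Omega/2\ge1/2$. Summing Lemma 7 over the run yields

$$
0\le\tfrac12\mathbb E\Omega_{\rm end}-\tfrac12\le\mathbb ES\le44K\ell .
$$

We now bound three failure events.

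1. Since $\mathbb E\Omega_{\rm end}\le89K\ell$, we have $\Pr(\Omega_{\rm end}>\bar\Omega)\le89/1024<1/10$.
2. Since $\mathbb ES\ge0$, we have $\mathbb E(-S)_+\le44K\ell$. Thus $\Pr(S<-440K\ell)\le1/10$.
3. Take $h=12\ln(10n)\le28\ell$ in Lemma 8. A union bound gives $\Pr(\max_aC_a>60\ell)\le1/10$.

Outside these events, the loop ends with a total duration $T'\ge T$. Because $G$ is affine,

$$
G(p)_a=\frac{\nu_aC_a}{T'}\le\eta\nu_a,\qquad\langle c,p\rangle=\frac S{T'}\ge-\eta K .
$$

The running time is established in Appendix D. ∎

## Appendix C. Extensive-form games

### C.1 Proof of Lemma 1

**Chains.** The size of a sequence or information set is the number of sequences in its subtree. In each information set, call an action of largest size *heavy* and the other action *light*. If a heavy action has children, call one child information set of largest size heavy as well.

A *chain* is a maximal path $I_1,s_1,\dots,I_k,s_k$ in which $s_j$ is the heavy action of $I_j$ and $I_{j+1}$ is the heavy child of $s_j$. The chains partition the information sets. Suppose one chain hangs from an action of another. Then its first information set has at most half the size of the other chain's first information set. Chains are therefore nested to depth $O(\log d)$.

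Fix a chain. Let $t_j$ be the light action of $I_j$, and put $s_0=\mathrm{par}(I_1)$. The chain's original equations are

$$
x_{s_{j-1}}=x_{t_j}+x_{s_j},\qquad1\le j\le k.\tag{5}
$$

**Construction.** Halve the integer interval $[1,k+1]$ recursively down to singletons, and give each resulting interval $B$ a variable $x_B$. For $j\le k$, identify $x_{[j,j]}$ with $x_{t_j}$. All the other interval variables are new.

Replace (5) by the following constraints, with actions on the left and parents on the right. The *entry* constraint is

$$
x_{[1,k+1]}=x_{s_0}.
$$

Each interval $[i,j]$ that is split into $[i,h]$ and $[h+1,j]$ has a *split* constraint and a *collecting* constraint:

$$
x_{[i,h]}+x_{[h+1,j]}=x_{[i,j]},\qquad x_{s_h}=x_{[h+1,j]}+x_{s_j}.
$$

The term $x_{s_j}$ is omitted when $j=k+1$. Finally, the whole system has the root constraint $x_\varnothing=1$.

Each $h\in\{1,\dots,k\}$ is the split point of exactly one interval. Hence each variable is an action of exactly one constraint. The bound on the number of variables and property 2 follow by inspection.

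**Levels.** Place the entry constraint one level after the constraint containing $s_0$. For an interval at recursion depth $q\ge0$, place its split and collecting constraints $2q+1$ and $2q+2$ levels after the entry. If its right endpoint satisfies $j\le k$, then $j$ is the split point of a strict ancestor interval. Thus $s_j$ belongs to a lower level, as required. Each chain uses $O(\log d)$ levels, which gives $H=O(\log^2d)$.

**Equivalence.** The split constraints imply $x_B=\sum_{j\in B}x_{[j,j]}$. The entry and collecting constraints then imply, by induction from the top interval,

$$
x_{s_h}=\sum_{j>h}x_{[j,j]},\qquad0\le h\le k .
$$

These identities give (5). Conversely, set $t_{k+1}=s_k$. Every plan extends to a flow by $x_B=\sum_{j\in B}x_{t_j}$, and the identities show that this extension is unique. This proves property 1.

The same formula expresses every variable as a sum of plan entries. Each $x_I$ equals $x_\varnothing$, some $x_{s_h}$, or some $x_B$, and each such variable accounts for at most two constraints. Each index $j$ lies in $O(\log d)$ intervals. This proves property 3. ∎

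### C.2 Value vectors

A *behavior* $b$ assigns to every constraint a probability distribution on its actions. It induces a flow $x^b$, computed in order of increasing level. Given gains $\gamma\ge0$ on the variables, define its *value vector* $w\ge0$ in order of decreasing level by

$$
w_I=\sum_{s\in I}b_s\Big(\gamma_s+\sum_{I':\,s\in P(I')}w_{I'}\Big).
$$

**Lemma 9.** *Let $w$ be the value vector of $b$ and $\gamma$.*

1. *If $x$ is proportional to $b$ within every constraint, then $\langle x,\gamma\rangle=\langle Ex,w\rangle$. In particular, $\langle x^b,\gamma\rangle=w_o$.*
2. *If $\langle x,\gamma\rangle\le1$ for all flows $x$, then $\sum_Ix_Iw_I\le H$ for all flows $x$.*

*Proof.* The definition of $w$ says that $\sum_{s\in I}b_s(\gamma-E^\top w)_s=0$ for every $I$. This proves the first claim.

For the second, let $\bar w$ be the value vector of a behavior that always selects an action maximizing the bracket. Backward induction gives $w\le\bar w$ and $E^\top\bar w\ge\gamma\ge0$. The first claim gives $\bar w_o\le1$.

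Fix a flow $x$ and a level $h\ge2$. Sum the inequalities $x_s(E^\top\bar w)_s\ge0$ over the variables in constraints of level below $h$. These include all parents of constraints of level at most $h$, so

$$
\sum_{\mathrm{level}(I)<h}x_I\bar w_I\ \ge\sum_{2\le\mathrm{level}(I)\le h}x_I\bar w_I .
$$

Cancelling common terms gives $\sum_{\mathrm{level}(I)=h}x_I\bar w_I\le\bar w_o\le1$. The same bound holds for $h=1$. Summing over the levels proves the claim. ∎

### C.3 Proof of Lemma 2

Let $\mathcal P$ consist of the vectors $(x,y,u,v)$ such that:

- $x$ and $y$ are flows;
- $u$ is a value vector of the first player for gains $Ay''$, for some flow $y''$;
- $v$ is a value vector of the second player for gains $A^\top x''$, for some flow $x''$.

The second claim of Lemma 9 applies to both $u$ and $v$.

**A solution in $\mathcal P$.** Let $(x^*,y^*)$ be an equilibrium. Let $u^*$ be the value vector of a maximizing behavior for $Ay^*$, and $v^*$ that of a minimizing behavior for $A^\top x^*$. Then

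$$
E^\top u^*\ge Ay^*,\qquad F^\top v^*\le A^\top x^*,
$$

so $G(p^*)\le0$. By these inequalities and the first claim of Lemma 9,

$$
u^*_o=\max_{x\in\mathcal X}x^\top Ay^*=\min_{y\in\mathcal Y}x^{*\top}Ay=v^*_o .
$$

Hence $\langle c,p^*\rangle=v^*_o-u^*_o=0$.

**Rounding.** Given $p=(x,y,u,v)\ge0$, normalize $x$ and $y$ within each constraint, using the uniform distribution when the sum is zero. This gives two behaviors. Let $\tilde x,\tilde y$ be their flows, which we identify with plans.

Fix flows $x',y'$. Let $u',v'$ be the value vectors of the two behaviors for the gains $Ay'$ and $A^\top x'$, respectively. The first claim of Lemma 9 gives

$$
\tilde x^\top Ay'=x^\top Ay'-\langle Ex-e,u'\rangle,\qquad x'^\top A\tilde y=x'^\top Ay+\langle f-Fy,v'\rangle .
$$

Since $Ex'=e$ and $Fy'=f$, we also have

$$
x'^\top Ay=\langle Ay-E^\top u,x'\rangle+u_o,\qquad x^\top Ay'=v_o-\langle F^\top v-A^\top x,y'\rangle .
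$$

With $p'=(x',y',u',v')\in\mathcal P$, these identities combine to give

$$
x'^\top A\tilde y-\tilde x^\top Ay'=\langle G(p),p'\rangle-\langle c,p\rangle .
$$

Maximizing over $x'$ and $y'$ proves the lemma. ∎

### C.4 Proof of Lemma 3

**A balanced plan.** Fix a player. For a sequence $s$, let $\omega_s$ be the sum of $\pi_{s'}$ over the sequences $s'$ in its subtree, including $s$. Define a positive plan $\xi$ on the player's tree by

$$
\xi_\varnothing=1,\qquad\xi_s=\xi_{\mathrm{par}(I)}\frac{\omega_s}{\sum_{s'\in I}\omega_{s'}}\quad(s\in I).
$$

For any plan $x$ and any information set $I$,

$$
\sum_{s\in I}\omega_s\frac{x_s}{\xi_s}=\Big(\sum_{s\in I}\omega_s\Big)\frac{x_{\mathrm{par}(I)}}{\xi_{\mathrm{par}(I)}} .
$$

Induction from the leaves shows that the sum of $\pi_{s'}x_{s'}/\xi_{s'}$ over the subtree of $s$ equals $\omega_sx_s/\xi_s$. At the root, this gives

$$
\sum_{\text{sequences }s}\pi_s\,x_s/\xi_s=\omega_\varnothing\le1.\tag{6}
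$$

Extend $x$ and $\xi$ to flows. Each constraint $I$ indexes a multiplier and so has a share $\pi_I$. By property 2 of Lemma 1, every index $a$ that is not a sequence has $m_a\le4$. Hence $\pi_a\le4\pi_s$ for every sequence $s$.

A ratio of sums of nonnegative terms is at most the sum of the ratios. Property 3 of Lemma 1 and (6) therefore give an explicit $Q=O(\log d)$ such that, for all flows $x$,

$$
\sum_{\text{variables }s}\pi_s\frac{x_s}{\xi_s}+\sum_{\text{constraints }I}\pi_I\frac{x_I}{\xi_I}\le Q.\tag{7}
$$

We take $Q$ and $H$ large enough for both players.

**The weights.** For each player, put $\mu_s=\xi_s$ on the variables and $\mu_I=\pi_I/\xi_I$ on the multipliers. Define

$$
\nu=\pi/\mu+|M|\mu+|c| .
$$

Then $\pi/\nu\le\mu$, so $|M|(\pi/\nu)\le|M|\mu\le\nu$. Also $|c|\le\nu$. Thus $\nu$ is admissible.

Let $p'=(x,y,u,v)\in\mathcal P$. We bound the three parts of $\langle\nu,p'\rangle$.

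1. The first player contributes $\sum_s\pi_sx_s/\xi_s+\sum_I\xi_Iu_I$ to $\langle\pi/\mu,p'\rangle$. This is at most $Q+H$, by (7) and Lemma 9. The same bound holds for the second player.
2. In $\langle|M|\mu,p'\rangle$, the two terms involving $A$ each pair two flows, so each is at most 1. Every flow satisfies $(|E|x)_I\le2x_I$. The terms involving $E$ are therefore at most
$$2\sum_I\xi_Iu_I+2\sum_I\pi_Ix_I/\xi_I\le2H+2Q,$$
and likewise for $F$.
3. By Lemma 9, $\langle|c|,p'\rangle=u_o+v_o\le2H$.

We may thus take $K=2+6Q+8H=O(\log^2d)$. Computing $\nu$ requires a constant number of passes over the trees and over $M$. ∎

### C.5 Proof of Theorem 2

Run Algorithm 1 on (1), with the $\nu$ and $K$ of Lemma 3 and with $\eta=\varepsilon/(2K)$. Since $p^*\in\mathcal P$, we have $\langle\nu,p^*\rangle\le K$, so Theorem 1 applies. With probability at least $7/10$, Lemma 2 then gives

$$
\mathrm{gap}(\tilde x,\tilde y)\le\eta\sup_{p'\in\mathcal P}\langle\nu,p'\rangle+\eta K\le\varepsilon .
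$$

The gap can be computed exactly in time $O(N)$, using two best responses found by backward induction. Repeat independent runs until it is at most $\varepsilon$. The expected number of runs is at most $10/7$.

Substituting $n=O(d)$, $m=O(N)$, $K=O(\log^2d)$ and $\ell=O(\log d)$ in Theorem 1 gives the stated expected time. ∎

## Appendix D. Implementation details

This appendix proves the running time in Theorem 1.

**Stored quantities.** We store $\sigma,z,\alpha,g$ and $\Omega$. For each row $a$, we keep a balanced binary tree of partial sums with leaves $\nu_a$ and $|M_{ab}|\sigma_b$. Its root holds $L_a$. One further tree has leaves $r_a$ and root $R$. Initialization costs $O(m\ell)$. Drawing a sample or changing a leaf costs $O(\ell)$, and any $\hat z_b$ can be evaluated in constant time.

**Steps.** A step that does not overflow changes only $z_a$. By (4), all sampling and all such updates together cost $O(K\ell^3\sqrt{mn}/\eta)$.

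**Refreshes.** A refresh at $a$ changes $g_b$ only when $M_{ba}\ne0$, so it costs $O(m_a)$. By (3), the expected cost of refreshing in one iteration is

$$
O\Big(\frac\theta R\sum_am_ar_a\Big)=O(\tau\beta m\bar\Omega).
$$

The durations sum to at most $T+1$. The total expected cost is therefore $O(T\beta m\bar\Omega)=O(K\ell^2\sqrt{mn}/\eta)$.

**Overflows.** An overflow at $a$ changes $g_b$, $L_b$ and $r_b$ only when $M_{ba}\neq0$, so it costs $O(m_a\ell)$. By Lemma 6, all overflows together cost $O(m\ell^2)$.

**The output.** The value $\hat p_a$ changes only when one of $z_a,g_a,L_a,\sigma_a$ changes. For each $a$, we keep its running weighted sum and the total duration at its last change. We update this sum just before each change and once at the end. This adds constant work to operations already counted.

The total expected running time is $O(m\ell^2+K\ell^3\sqrt{mn}/\eta)$. ∎
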